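# The Sharkovskii theorem for almost one-dimensional maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be the unit ball of a Hilbert space of finite or infinite dimension, and let $F$ be a map of $\mathbb R\times B$ into itself with relatively compact image. Suppose that the first two derivatives of $F$ are bounded by $M\ge 2$ and that its derivative along $B$ is at most $M^{-C}$, where $C$ is an absolute constant. We prove that the set of periods of cycles of $F$ is a tail of the Sharkovskii ordering. No assumption is made on the entropy, the invertibility or the critical points of $F$. In particular, the Sharkovskii theorem holds without exceptions

1. on a whole $C^2$-neighborhood, in any dimension, of any smooth map of an interval into its interior;
2. for the Hénon maps $(x,y)\mapsto(a-x^2+by,\,x)$ with arbitrary $a$ and $|b|\le b_0$.

## 0. Introduction

Denote by $P(\varphi)$ the set of periods of cycles of a map $\varphi$. The *Sharkovskii ordering* of the positive integers is
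$$3\prec5\prec7\prec\dots\prec2\cdot3\prec2\cdot5\prec\dots\prec4\cdot3\prec4\cdot5\prec\dots\prec8\prec4\prec2\prec1 .$$
Let $S(k)$ consist of $k$ and all integers following it, and let $S(2^\infty)=\{1,2,4,\dots\}$.

**Theorem [S].** *If $h$ is a continuous map of a compact interval into itself, then $P(h)=S(k)$ for some $k\in\mathbb N\cup\{2^\infty\}$.*

It is an old problem to find out how much of this theorem survives away from the interval. For trees the answer depends on the branching. Blokh [B1] showed that on a tree with $e$ endpoints a period $n>1$ implies almost all periods exactly when $n$ has no prime divisor less than $e+1$. More precise descriptions are given in [Ba] and [AJM]. On a disk a rotation shows that a period need imply nothing but a fixed point.

The systems which interval maps are used to model lie between these cases. They are multidimensional, but they contract all directions except one very strongly. The following was known.

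- The Sharkovskii theorem holds for triangular maps of a cube [K].
- Fix an interval map $h$ and finitely many integers which follow a period of $h$. Zgliczyński [Z] proved that they are periods of every sufficiently small multidimensional perturbation of $h$. The admissible size of the perturbation depends on the chosen integers, and the periods created by the perturbation are not controlled.
- Crovisier, Pujals and Tresser [CPT, Theorem C] proved that a diffeomorphism of the disk which is close to a $C^2$ interval map and has *zero entropy* has set of periods $S(2^i)$, $i\le\infty$. For Hénon maps see also [CLM].

The difficulty is that folding makes such a system resemble a map of a tree with infinitely many branches (see [CP]), and then the results on finite trees give no information. We show that the Sharkovskii theorem nevertheless holds in full.

Let $B$ be the closed unit ball of a real Hilbert space, and let $X=\mathbb R\times B$ with coordinates $(x,y)$. We call a $C^1$ map $F:X\to X$ *almost one-dimensional* if $F(X)$ has compact closure and, for some $M\ge2$,
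$$\|DF\|\le M,\qquad \operatorname{Lip}(DF)\le M,\qquad \|\partial F/\partial y\|\le M^{-C},\quad\text{where } C=10^{19}.$$
We make no attempt to optimize $C$. It depends neither on the map nor on the dimension.

**Theorem 1.** *If $F$ is almost one-dimensional, then $P(F)=S(k)$ for some $k\in\mathbb N\cup\{2^\infty\}$.*

So for these maps period 3 implies all periods, and an odd period $n>1$ implies all periods from $n-1$ on.

**Corollary 1.** *Let $I$ be a compact interval, let $B$ be finite-dimensional, and let $h:I\to\operatorname{int}I$ and $h_1:I\to B$ be $C^2$ maps. Then the conclusion of Theorem 1 holds for every map $F:I\times B\to I\times B$ in some $C^2$-neighborhood of $(x,y)\mapsto(h(x),h_1(x))$.*

**Corollary 2.** *There is $b_0>0$ such that for all $a\in\mathbb R$ and $|b|\le b_0$ the set of periods of the Hénon map $H(x,y)=(a-x^2+by,\,x)$ is empty or equal to some $S(k)$.*

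Some restriction on $b$ is necessary. For $a=1$, $b=-1$ the origin has period 3 and there is no cycle of period 2.

In Section 1 we show that most points of every cycle lie on stable hypersurfaces which cut $X$ in two. Smoothness is used only there. The construction of such hypersurfaces through expanding points goes back to [BC] and [WY], and their use as separators follows [CP]. Here we need them for all cycles, including attracting ones.

These hypersurfaces order most points of a cycle linearly, but the remaining points cannot be ignored. In Section 2 we construct new cycles using only the ordered points. The new cycles are again mostly ordered, so the construction can be repeated. In Section 3 this gives a descent which ends at period 3. Its counting of passages around a fixed point is inspired by the rotation numbers of [B2] and [BM]. Theorem 1 and the corollaries are proved in Section 4.

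### Notation

$F$ is an almost one-dimensional map and $F^n$ is its $n$-fold iterate;

a *period* is always a least period;

$\gamma=10^{-7}$, $\ A=10^8$, $\ L=M^{A^2+1}$, $\ \theta=L^{-20}$, $\ \varepsilon=M^{-C}$, so that $\varepsilon\le\theta^{10}$;

a *wall* is the graph $\{x=\varphi(y)\}$ of a 1-Lipschitz function $\varphi:B\to\mathbb R$;

the *sides* of a wall are the open sets $\{x<\varphi(y)\}$ and $\{x>\varphi(y)\}$.

## 1. Preliminary lemmas

**Lemma 1.** *Let $z\in X$, $T\ge0$, and let $w$ be a unit vector such that $|DF^j(z)w|\ge M^{-A^2j}$ for $0\le j\le T$. Then there is a wall through $z$ all of whose points $p$ satisfy $|F^jp-F^jz|\le\theta^j$ for $1\le j\le T+1$.*

*Proof.* Let $z=(x_0,y_0)$. If $T=0$, take the wall $\{x=x_0\}$. Let $T\ge1$ and put
$$z_j=F^jz,\qquad w_j=DF^j(z)w,\qquad D_{i,j}=DF^{j-i}(z_i),\qquad a=\frac{\partial F}{\partial x}(z).$$

**Step 1.** *For $1\le i\le T$ there are linear functionals $\ell_i$ such that $\|\ell_i\|\le L^{4i}$, $|\ell_1(a)|\ge1/2$, and the operators $E_{i,j}v=D_{i,j}v-\ell_i(v)w_j$ satisfy $\|E_{i,j}\|\le\varepsilon^{j-i}L^{5j}$ for $i\le j\le T$.*

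Every 2-plane contains a unit vector with zero $x$-component. Hence $DF$ multiplies areas by at most $M\varepsilon$. For a unit vector $v$ write $D_{i,j}v=c_jw_j+\rho_j$ with $\rho_j\perp w_j$. Then $|\rho_j||w_j|\le(M\varepsilon)^{j-i}|w_i|$, and so
$$|\rho_j|\le\varepsilon^{j-i}L^j,\qquad |c_{j+1}-c_j|\le \frac{M|\rho_j|}{|w_{j+1}|}\le\varepsilon^{j-i}L^{2j+1}.$$
Thus $|c_T-c_j|\le2\varepsilon^{j-i}L^{2j+1}$, and $\ell_i(v)=c_T$ satisfies both norm estimates. Finally, $\ell_1(w_1)=1$ and $w_1$ is within $\varepsilon$ of a vector $ta$ with $|t|\le1$. So $|\ell_1(a)|\ge1-\varepsilon L^4\ge 1/2$.

**Step 2.** *Let $n_0,\dots,n_{T-1}$ be vectors with $|n_i|\le s\theta^{2i}$. Put*
$$\xi=-\frac1{\ell_1(a)}\sum_{i}\ell_{i+1}(n_i),\qquad \zeta_j=\xi D_{1,j}a+\sum_{i<j}D_{i+1,j}n_i\quad(1\le j\le T).\tag{1}$$
*Then $\|(\xi,\zeta)\|:=\max\big(|\xi|,\ \max_j\theta^{-j}|\zeta_j|\big)\le\theta^{-2}s$.*

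Indeed, $|\xi|\le4L^4s$. By the choice of $\xi$,
$$\zeta_j=\xi E_{1,j}a+\sum_{i<j}E_{i+1,j}n_i-w_j\sum_{i\ge j}\ell_{i+1}(n_i).$$
Hence $|\zeta_j|\le8L^{5j+5}\theta^{2j-2}s\le\theta^{j-2}s$.

**Step 3.** *Construction of the wall.*

Fix $y\in B$. For $\|(\xi,\zeta)\|\le\theta^4$ put
$$n_0=F(x_0+\xi,y)-z_1-\xi a,\qquad n_i=F(p_i)-z_{i+1}-DF(z_i)(p_i-z_i)\quad(1\le i<T),$$
where $p_i$ is the point of $X$ nearest to $z_i+\zeta_i$. Let $\Phi_y(\xi,\zeta)$ be given by the right-hand sides of (1).

The function $F(\cdot,y)-F(\cdot,y_0)$ is bounded by $2\varepsilon$ on $\mathbb R$ and has a $2M$-Lipschitz derivative. So this derivative is bounded by $4\sqrt{M\varepsilon}$. Therefore $n_0$ is $2M\theta^4$-Lipschitz in $\xi$. Also $n_i$ is $M\theta^{i+4}$-Lipschitz in $\zeta_i$.

By Step 2, $\Phi_y$ has Lipschitz constant at most $2M\theta^2\le1/2$, and $\|\Phi_y(0)\|\le2\varepsilon\theta^{-2}\le\theta^4/2$. Hence $\Phi_y$ has a unique fixed point $(\xi(y),\zeta(y))$ in the ball of radius $\theta^4$. It vanishes for $y=y_0$ and is $2\varepsilon\theta^{-2}$-Lipschitz in $y$.

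By induction $z_j+\zeta_j(y)=F^j(x_0+\xi(y),y)$. So on the wall $\{x=x_0+\xi(y)\}$ we have $|F^jp-z_j|\le\theta^{j+4}$ for $1\le j\le T$. One more iterate multiplies distances by at most $M$. ∎

We call a periodic point $z$ *regular* if there is a wall through $z$ all of whose points $p$ satisfy $|F^jp-F^jz|\to0$. For each regular point we fix one such wall and call it *the wall of $z$*.

**Lemma 2.** *In every cycle of $F$ the proportion of regular points is at least $1-\gamma$.*

*Proof.* Let $z_t=F^tz_0$ run through the cycle and let $T$ be large. Call $t\in[0,T)$ *successful* if some wall through $z_t$ satisfies
$$|F^jp-z_{t+j}|\le M^{-j/2}\qquad(1\le j\le T-t).\tag{2}$$
The walls through a given point form a compact set for pointwise convergence. So a point which admits such walls for arbitrarily large $T-t$ is regular. It is therefore enough to show that at most $6T/A$ moments are not successful.

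Divide $[0,T)$ into consecutive blocks. The length of the block starting at $s$ is the least $k\ge1$ with $\|DF^k(z_s)\|<M^{-Ak}$, except that the last block is cut off at $T$. Going backwards, assign to a block of length $k$ the number
$$q=4k+q'-\min(q'/2,\,Ak),\tag{3}$$
where $q'$ is the number of the next block, and $q'=0$ for the last block.

The derivative of $F^k$ is $M^{2k}$-Lipschitz. Suppose that $|p-z_s|=r\le M^{-q}$ and the block is not the last one. Then by (3)
$$|F^kp-z_{s+k}|\le M^{-Ak}r+M^{2k}r^2\le\min\big(M^{-q'},\,M^{-k}r\big).\tag{4}$$

In each block choose a unit vector $w$ with $|DF^{k-1}(z_s)w|\ge M^{-Ak}$, and put $w_i=DF^i(z_s)w$. We claim that the moment $s+i$, $0\le i<k$, is successful if

(a) $|w_j|\ge M^{-A^2(j-i)}|w_i|$ for $i\le j\le k-1$;

(b) $2A(k-i)\ge q'$.

By (a), Lemma 1 gives a wall which satisfies (2) up to the end of the block. By (b), its image at that moment is within $\theta^{k-i}\le M^{-q'}$ of the orbit. Now consider a later block, of length $k_1$, reached after $j_0$ iterates. By (4), at its start the distance is at most $\min(M^{-4k_1},M^{-j_0})\le M^{-2k_1-j_0/2}$. This gives (2) throughout that block and proves the claim.

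The failures of (a) are counted as in Pliss' lemma [P]. Going from left to right, cover them by disjoint intervals $[i,j)$ with $|w_j|<M^{-A^2(j-i)}|w_i|$. If their total length is $l$, then $-Ak\le-A^2l+k$, so $l\le2k/A$.

Condition (b) fails for at most $A^{-1}\min(q'/2,Ak)$ moments of the block. Summing (3) over the blocks shows that these numbers add up to at most $4T/A$. ∎

Thus for any $l$ periodic points, the moments $t$ at which all their $F^t$-images are regular form a periodic set of density at least $1-l\gamma$.

The *cell* of a periodic point $z$ is the connected component containing $z$ of the set $\{p:|F^jp-F^jz|\to0\}$. Distinct periodic points have disjoint cells, and $F$ maps the cell of $z$ into the cell of $Fz$. The wall of a regular point $w$ lies in its cell. Hence every other cell lies on one side of this wall. In particular, the regular points are linearly ordered by their walls. We say that a regular point $w$ is *between* two periodic points if they lie on different sides of its wall. These two points need not be regular.

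Given a regular point $w$ and a side of its wall, we define the *projection* onto this side. It fixes the closure of the side and moves all other points to the wall, parallel to the $x$-axis. We also let it act *formally* on periodic points: $z$ is kept if it lies on the chosen side, and is replaced by $w$ otherwise. The projection maps the cell of $z$ into the cell of its formal image. The map $F$ acts on periodic points as usual.

A *scheme* is a finite cyclic sequence of maps, each equal to $F$ or to a projection, with at least one equal to $F$. A *solution* of the scheme is a closed trajectory which already lies on the chosen open side whenever a projection is applied. So a solution is a periodic orbit of $F$. A *false solution* is a closed trajectory of the formal action in which the output of some projection is the point $w$ defining that projection.

**Lemma 3.** *Every scheme has a solution or a false solution.*

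*Proof.* By the Schauder theorem the composition of the maps of the scheme has a fixed point. Follow its trajectory. If the output of no projection lies on the corresponding wall, we have a solution. Otherwise one point of the trajectory lies in a cell, and hence all of them do. The periodic points of these cells form a false solution. ∎

## 2. Constructing cycles

In this section and the next, $N\ge1$ is arbitrary and $G=F^N$. The map $F$ permutes the periodic points and preserves their $G$-periods. So we may *shift time*, that is, replace all points under consideration by their $F^r$-images.

Let $\beta$ be a fixed point of $G$. We call $t$ a *$\beta$-moment* if $F^t\beta$ is regular. A *code* for $\beta$ is an $N$-periodic choice of a side of the wall of $F^t\beta$ at every $\beta$-moment $t$. A point $z$ *obeys* the code at such a moment if $F^tz$ lies on the chosen side.

Given a code, let $\widetilde G$ be the composition of $N$ copies of $F$ in which the projection onto the chosen side is inserted at every $\beta$-moment in $(0,N]$. Formally, $\widetilde Gz=Gz$ if $z$ obeys the code at all these moments, and $\widetilde Gz=\beta$ otherwise. On periodic points we always use this formal action.

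**Lemma 4.** *Let $(a_i,b_i)$, $0\le i\le l$, be pairs of distinct regular points with $(a_l,b_l)=(b_0,a_0)$, and let $H_0,\dots,H_{l-1}$ be iterates of $F$. Suppose that $a_{i+1}$ equals $H_ia_i$ or is between $H_ia_i$ and $b_{i+1}$. Suppose the same with $a$ and $b$ interchanged. Then there are points $p_i$ strictly between the walls of $a_i$ and $b_i$ such that $H_ip_i=p_{i+1}$ and $p_l=p_0$.*

*The same holds if every $H_i$ is $\widetilde G$, provided $\beta$ is not strictly between the walls of any pair. In this case $p_{i+1}=Gp_i$.*

*Proof.* After $H_i$ insert the two projections onto the strip bounded by the walls of $a_{i+1}$ and $b_{i+1}$. A false solution of this scheme passes through some $a_i$ or $b_i$ at the $i$-th place. This is so even if it passes through $\beta$, since the next two projections turn $\beta$ into a point of the pair. Formally $a_i$ goes to $a_{i+1}$ and $b_i$ goes to $b_{i+1}$, so a full turn interchanges the two points. Hence there is no false solution, and Lemma 3 applies. ∎

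**Lemma 5.** *Let $x$ be regular and let $x_0=x,x_1,\dots$ be its trajectory under $G$ or under $\widetilde G$. Let $d,j,l\ge1$ and $k=j+ld$. Suppose that $x_d,x_j$ lie on one side $V$ of the wall of $x$, and $x_{j+d},x_{j+2d},\dots,x_k$ lie on the other side $U$. Then there is a point $p$ with*
$$G^kp=p,\qquad G^jp\in V,\qquad G^{j+d}p,\ G^{j+2d}p,\ \dots,\ G^kp\in U.$$
*In the case of $\widetilde G$, the point $p$ always obeys the code.*

*Proof.* Take $k$ copies of $G$ (or of $\widetilde G$). Project onto $V$ after the copy number $j$, and onto $U$ after the copies $j+d,\dots,k$.

Suppose that a false solution equals $x$ after one of these projections. Since $x_d\in V$, it equals $x$ after each of the following ones, up to the copy number $k$. During the next turn it follows $x_0,\dots,x_k$. It ends at $x_k\ne x$, which is a contradiction.

Any other false solution passes through the orbit of $\beta$ and stays there. This is impossible because $\beta$ cannot lie in both $U$ and $V$. So Lemma 3 gives a solution. ∎

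**Lemma 6.** *Let $Q$ be a $G$-cycle of period $n\ge3$. Then there are a moment $r$, a regular point $y\in F^rQ$ and a $G$-cycle $Q'$ with period in $[2,4n/5]$ such that $F^rQ'$ has points on both sides of the wall of $y$. If the points of $Q$ always obey a code, then $Q'$ can be chosen with the same property. In particular, if $G$ has a cycle of period greater than 1, then $2\in P(G)$.*

*Proof.* Choose three points which divide $Q$, in the order of time, into arcs of length at least $\lfloor n/3\rfloor\ge n/5$. Shift time so that all three are regular, and let $y$ be the one which is between the other two. Among its first $4n/5$ iterates under $G$, the point $y$ visits both sides of its wall. Let $G^{j+1}y$ be the first iterate which is not on the side of $Gy$. Apply Lemma 5 with $d=l=1$. The last statement follows by repeating the construction. ∎

A *chain of length $n$* for $\beta$ is an $nN$-periodic sequence of periodic points $w_t\ne F^t\beta$ such that for every $t$ one of the following holds:

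- $w_t=Fw_{t-1}$;
- $w_t$ is regular and is between $Fw_{t-1}$ and $F^t\beta$.

In the second case we say that the chain *jumps* at $t$. Chains replace the loops of intervals issuing from a fixed point which are used for trees in [B1]. At a $\beta$-moment a jump does not change the side of the wall of $F^t\beta$.

**Lemma 7.** *For every chain $(w_t)$ of length $n$ there is a point $p$ with $G^np=p$ such that $F^tp$ and $w_t$ lie on the same side of the wall of $F^t\beta$ at every $\beta$-moment $t$.*

*Proof.* Among the chains with the given length and the given sides choose one with the fewest jumps. We show that it has none. Suppose it jumps, say at the moment $0$. Take $nN$ copies of $F$ and insert the following projections, in this order:

1. at each $\beta$-moment $t$, onto the side of the wall of $F^t\beta$ containing $w_t$;
2. at each jump $t\not\equiv0\pmod{nN}$, onto the side of the wall of $w_t$ containing $F^t\beta$;
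3. at the moment $0$, onto the side of the wall of $w_0$ *not* containing $\beta$.

A solution would be a chain without jumps. So there is a false solution. Let $v_t$ be its value after all projections of the moment $t$.

If $v_0=w_0$, then $v_t=w_t$ for $0\le t<nN$, and $v_{nN}=Fw_{nN-1}\ne w_0$. This is impossible, so $v_0\ne w_0$.

Consequently the false solution never takes the value $F^t\beta$ at a moment $t$. Otherwise it would follow the orbit of $\beta$ until projection 3 replaced it by $w_0$. So only the projections 2 change it, and every such change is a jump. Hence $(v_t)$ is a chain with the same sides and fewer jumps, a contradiction. ∎

## 3. Sparse cycles and period three

Let $\beta$ be a fixed point of $G$ with a code, and let $G^np=p\ne\beta$. We call the interval of time $[iN,(i+1)N)$ the *$i$-th step*. A step is *exceptional* if $p$ disobeys the code at one of its $\beta$-moments, and *ordinary* otherwise. We say that these data form a *sparse cycle of length $n$* if the number $k$ of exceptional steps among the first $n$ satisfies
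$$1\le k\le n/5,\qquad 10k\le n+20 .$$
By Lemma 7, a chain satisfying these inequalities gives a sparse cycle of the same length.

We say that a periodic point $x$ *moves away* from $\beta$ if $x$ is regular and is between $\beta$ and $Gx$. The *code of $x$* is the code given by the sides of $F^tx$ at the $\beta$-moments $t\in(0,N]$.

**Lemma 8.** *Suppose that $x$ moves away from $\beta$ and disobeys its own code at some moment in $(0,mN]$. Then $G$ has a sparse cycle of length $80m$, with respect to some fixed point $\beta'$.*

*Proof.* Clearly $m\ge2$. For the code of $x$ we have $\widetilde Gx=Gx$ and $\widetilde G^mx=\beta$. These two points are on different sides of the wall of $x$, and the $\widetilde G$-trajectory of $x$ never returns to $x$. So Lemma 5 with $d=l=1$ gives a $G$-cycle $Q_1$ of period at most $m$ which obeys the code and has points on both sides of the wall of $x$.

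Applying Lemma 6 repeatedly, we get cycles $Q_1,\dots,Q_s$ which obey the code and whose periods add up to at most $5m$. The last one, $Q_s=\{q,q'\}$, has period 2.

Apply Lemma 4 to the pairs $(F^tq,F^tq')$ at the successive moments when both points are regular, during $N$ units of time. We get a fixed point $\beta'$ of $G$ such that $F^t\beta'$ is strictly between the walls of $F^tq$ and $F^tq'$ at all these moments.

Choose a moment $\tau$ at which the images of $q,q',\beta,\beta'$ are all regular. Since $Q_s$ obeys the code, $F^\tau q$ and $F^\tau q'$ lie on the same side of the wall of $F^\tau\beta$. Renaming $q$ and $q'$ if necessary, we see that the four points are ordered as
$$F^\tau\beta,\quad F^\tau q,\quad F^\tau\beta',\quad F^\tau q' .$$

We now construct a chain for $\beta'$.

1. At the moment $\tau$ jump from $F^\tau\beta$ to $F^\tau q$, and follow this point for two steps.
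2. Pass from $Q_s$ to $Q_{s-1}$, then to $Q_{s-2}$, and so on, and finally from $Q_1$ to $x$. Each passage is possible within one period of the current cycle. Indeed, at the appropriate moments modulo $N$ this cycle visits both sides of the wall of a point of the next orbit, and one of these sides does not contain the image of $\beta'$.
3. Follow $x$. Within $m$ steps it visits both sides of the wall of some $F^t\beta$, at two moments congruent modulo $N$. At one of them jump to $F^t\beta$.
4. Follow $\beta$ until the total length is $80m$.

Parts 1–3 take at most $2+5m+m\le7m$ steps. Take as the code for $\beta'$ the sides on which the points $F^t\beta$ lie. Then at most $7m+1\le8m$ steps are exceptional. At least one step is exceptional, because the chain passes through $F^\tau q'$. Lemma 7 completes the proof. ∎

**Proposition 1.** *If $G$ has a sparse cycle, then $3\in P(G)$.*

*Proof.* Among all sparse cycles, for all fixed points and all codes, choose one of least length $n$. Keep the notation $\beta,p,k$. By minimality, $n$ is the $G$-period of $p$. We divide the proof into steps. The first two treat the case $n\le10^6$, and the others show that no other case occurs.

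Let $n\le10^6$. By Lemma 2 there is a $\beta$-moment $r$ at which all points $y_i=F^{iN+r}p$ are regular. At most $k$ of them lie on the side not prescribed by the code. So the cyclic sequence $(y_i)$ changes sides at most $2k\le 2n/5$ times. Shift time so that $r=0$.

**Step 1.** *If $n\le10^6$ and some $y_i$ moves away from $\beta$, then $3\in P(G)$.*

We use a standard argument for interval maps (cf. [LMPY]). Let $x=y_i$ and let $\widetilde G$ correspond to the code of $x$. There are both ordinary and exceptional steps, so the sequence of sides of the orbit is not $N$-periodic. Hence the $\widetilde G$-trajectory of $x$ reaches $\beta$. Until then it stays on one side of the wall of $\beta$. Order its points so that $\beta$ is the smallest. Then $x<\widetilde Gx$.

Let $z$ be the largest point of the trajectory with $z<x$ and $\widetilde Gz\le z$; possibly $z=\beta$. Let $w$ be the predecessor of the first point of the trajectory which is $\le z$. Then $w>x$ by the choice of $z$. Let $u$ be the predecessor of the first point which is $\ge w$. We have
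$$z<u<w,\qquad \widetilde Gz\le z,\qquad \widetilde Gu\ge w,\qquad\widetilde Gw\le z .$$
Lemma 4 applied to the pairs $(z,u),(z,u),(u,w),(u,z)$ gives a point of $G$-period 3.

**Step 2.** *If $n\le10^6$ and no $y_i$ moves away from $\beta$, then $3\in P(G)$.*

Now whenever $y_i$ and $y_{i+1}$ are on the same side, $y_{i+1}$ is the closer one to $\beta$ in the linear order. In particular, both sides are visited.

Consider chains which jump only at multiples of $N$ and pass through points $y_i$ at all multiples of $N$. Record such a chain by the cyclic sequence $v_1,\dots,v_l$ of these points, and let $s$ be its number of changes of side. Choose a shortest chain with $0<3s\le2l$. One exists, since $(y_i)$ satisfies these inequalities.

Since $s<l$, some $v_i$ and $v_{i+1}$ are on the same side. Then $v_{i+1}$ is closer to $\beta$, so deleting $v_i$ leaves a chain with the same $s$. By minimality $3s>2(l-1)$. As $s$ is even, $3s=2l$.

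Consider the closed walk which goes up by 1 at a change of side and down by 2 otherwise. Suppose that two positions have the same level. Both arcs determined by them then satisfy $3s'=2l'$, where $l'$ is the length of the arc and $s'$ its number of changes. So $s'$ is even and the two points are on the same side. The arc starting at the point closer to $\beta$ closes up to a shorter chain, a contradiction.

Hence all levels are distinct. The climb from the lowest level to the highest visits all levels, so the walk returns in a single move. Thus $l=3$ and $s=2$, and Lemma 7 gives a point of period 3.

From now on suppose that $n>10^6$, and put $m=\lfloor n/100\rfloor\ge 10^4$. By Lemma 2 there is a $\beta$-moment $r\in[0,N)$ such that at most $2\gamma n\le m/10^4$ of the $n$ points $y_i=F^{iN+r}p$ are not regular. We call an index $i$ *regular* if $y_i$ is regular. Sides now refer to the wall of $F^r\beta$. We use two operations.

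*Splitting.* Let $i<j<i+n$ be regular indices with $y_i,y_j$ on the same side. One of the two arcs of the orbit between $y_i$ and $y_j$, namely the one starting at the point closer to $F^r\beta$, closes up to a chain by one jump. The steps of this chain are those lying strictly inside the arc, together with one step composed of parts of the steps $i$ and $j$. The composed step is ordinary if both $i$ and $j$ are.

*Merging.* Call $i$ *mixed* if the steps $i+1,\dots,i+m$ are not all of the same kind. Let $i$ be mixed, and let $y_i,y_{i+1}$ be regular and on the same side. The point $y_i$ disobeys its own code within $m+1$ steps. Since $80(m+1)<n$, Lemma 8 and minimality show that $y_i$ does not move away from $F^r\beta$. So it is the long arc that closes up. We get a chain of length $n-1$ in which the steps $i$ and $i+1$ are merged into one.

**Step 3.** *We have $10k=n+20$.*

At least $n-2k\ge m$ indices $i$ have both steps $i$ and $i+1$ ordinary. At least $m-1$ of them are mixed. Indeed, if one of them is not mixed, there is a run of more than $m$ ordinary steps, and we take the $m-1$ indices preceding the last index of this run.

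So we can merge two ordinary steps with regular indices. This preserves $k$. If $10k\le n+19$, the result gives a shorter sparse cycle, which is impossible.

Define the *level* $\phi(i)$ by $\phi(i+1)=\phi(i)+9$ if the step $i$ is exceptional, and $\phi(i+1)=\phi(i)-1$ otherwise. Then $\phi(i+n)=\phi(i)+20$. The *excess* of a chain of length $l$ with $k'$ exceptional steps is $10k'-l$. A chain gives a sparse cycle if its excess is $0$. It also gives one if its excess lies in $[0,20]$ and $l\ge20$.

**Step 4.** *If $i<j\le i+n-20$ are regular indices of ordinary steps, then $\phi(i)\ne\phi(j)$.*

Both $y_i$ and $y_j$ lie on the side prescribed by the code. If $\phi(i)=\phi(j)$, splitting gives a chain of excess $0$, or a chain of excess $20$ and length at least $20$. Both contradict minimality.

Renumber the steps and normalize $\phi$ so that $\phi(0)=0=\min_{i\ge0}\phi(i)$. Let $h=\phi(c)$ be the maximum of $\phi$ on $[0,n]$. By Step 4, $h\ge0.8n$. Hence $m<h/9\le c\le n-20$, and the step $c$ is ordinary. Call an index $i\in[0,c)$ *suitable* if $y_i$ is regular and lies on the side prescribed by the code.

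**Step 5.** *The suitable indices have at least $m/20$ different levels.*

If $[0,c)$ contains at least $m/10$ ordinary steps, this follows from Step 4. Suppose that it contains fewer, and consider the indices $c-m<i\le c-2$. For all but at most $2(m/10+m/10^4)$ of them, both $i$ and $i+1$ are regular indices of exceptional steps.

Such an $i$ is mixed, because the step $c$ is ordinary. The points $y_i$ and $y_{i+1}$ lie on different sides, since merging two exceptional steps would give a shorter sparse cycle. So one of $i,i+1$ is suitable. We obtain at least $m/3$ suitable indices of exceptional steps.

Between two exceptional steps which start at the same level $\ell$ there is an ordinary step from $\ell+1$ to $\ell$. So these indices have at least $m/3-m/10$ different levels. This proves Step 5.

We can now finish the proof. On $[c,n]$ the level descends from $h$ to $20$. So every integer in $[21,h]$ is the level of an ordinary step $j\in[c,n)$. Since $m/20>61+m/10^4$, Step 5 allows us to choose a suitable $i$ with
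$$20\le i\le c-20,\qquad 11\le\phi(i)\le h-10,$$
and a regular index $j\in[c,n)$ of an ordinary step with $\phi(j)=\phi(i)+10$.

Split the orbit at $i$ and $j$. Both arcs have length at least $20$. If the arc from $i$ to $j$ closes up, its excess is $0$ or $10$. If the other arc closes up, its excess is $10$ or $20$. In either case we get a shorter sparse cycle. This contradiction shows that $n\le10^6$. ∎

## 4. The description of the sets of periods

First we treat odd periods.

**Proposition 2.** *Let $g=F^N$ and let $n$ be the least odd period of $g$ greater than 1. Then $P(g)$ contains all even numbers and all odd numbers greater than $n$.*

*Proof.* Let $x_i=g^ix_0$ be a $g$-cycle of period $n$. The moments at which the images of $x_0,\dots,x_9$ are all regular have density at least $1-10\gamma$. After a shift of time we may assume that $0$ is such a moment and that $[0,N)$ contains at least $N/2$ of them.

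**Step 1.** *For some $i\in[0,8]$ the point $x_i$ is between $x_{i+1}$ and $x_{i+2}$.*

Suppose not, and fix $i\in[0,8]$. Then $x_{i+1}$ and $x_{i+2}$ lie on one side of the wall of $x_i$. By induction, $x_{i+j}$ lies on this side for every odd $j<n$. Otherwise Lemma 5 with $d=2$, $l=1$ would give an odd period strictly between 1 and $n$. Call $i$ *rising* if this side is the right one, and *falling* otherwise.

The indices $i$ and $i+2\le8$ are of different types, because $x_i=x_{(i+2)+(n-2)}$. For $n\le7$ this contradicts the fact that $n$ is odd. For $n\ge9$ choose a rising index in each of the pairs $\{0,2\}$, $\{3,5\}$, $\{6,8\}$. The three cyclic gaps between these indices are odd. So each of the three points lies to the right of the previous one, which is impossible.

Denote the point found in Step 1 by $x$. Apply Lemma 4 to the pairs $(F^tx,F^tgx)$ at the moments $t\in[0,N)$ when both points are regular, and to the pair $(gx,x)$ at the moment $N$. We get a fixed point $\alpha$ of $g$ with the following properties.

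(i) The point $x$ is between $\alpha$ and $g^2x$.

(ii) At some $\alpha$-moment $r\in[0,N)$ the points $F^rx$ and $F^rgx$ lie on different sides of the wall of $F^r\alpha$.

Property (ii) holds because at least $N/2$ moments were used, and at most $\gamma N$ of them are not $\alpha$-moments.

**Step 2.** *$P(g)$ contains $n+2j$ for every $j\ge1$.*

Consider the following chain for $g$ and $\alpha$. It follows $x$ for $n$ steps. Then, $j$ times in a row, it follows $x$ for two steps and jumps from $g^2x$ to $x$, which is allowed by (i). Lemma 7 gives a point with the same sides. Let $n'$ be its $g$-period, an odd divisor of $n+2j$.

By (ii), $n'>1$, and so $n'\ge n$. If $n'<n+2j$, then $n+2j\ge3n'$ and $2j\ge2n'$. But the sides at the moments $r+iN$ alternate for $2j$ consecutive values of $i$. This is incompatible with the odd period $n'$.

Put $G=g^2$. By (i), $x$ moves away from $\alpha$ under $G$. By (ii), its code prescribes opposite sides at the moments $r$ and $r+N$. Hence a periodic point which always obeys this code has even $g$-period. Since $n$ is odd, $x$ itself disobeys the code at the moment $r+nN$. Thus $\widetilde G^{(n+1)/2}x=\alpha$.

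**Step 3.** *$P(g)$ contains $2k$ for every $k\ge n-1$.*

Let $V$ be the side of the wall of $x$ containing $Gx$, and let $j$ be the last index with $\widetilde G^jx\in V$. Then $1\le j\le(n-1)/2$, and all later iterates lie on the other side. Lemma 5 with $d=1$ gives a point $p=G^kp$ which obeys the code, such that $G^jp\in V$ and the next $k-j\ge k/2$ iterates are not in $V$. So the $G$-period of $p$ is $k$, and its $g$-period is $2k$.

**Step 4.** *$P(g)$ contains all even numbers.*

By Lemma 6, $2\in P(g)$. Together with Steps 2 and 3, this proves the proposition when $n=3$, for every $N$.

In general, Lemma 8 and Proposition 1 show that $3\in P(G)$. Applying the case just proved to $G$, we get a point of $G$-period $k$ for every $k>1$. Its $g$-period is $2k$, unless $k$ is odd and its $g$-period is $k$. The latter is impossible for $k<n$, and the values $k\ge n$ are covered by Step 3. ∎

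**Theorem 1.** *If $F$ is almost one-dimensional, then $P(F)=S(k)$ for some $k\in\mathbb N\cup\{2^\infty\}$.*

*Proof.* By the Schauder theorem $1\in P(F)$. It remains to show that $n\in P(F)$ implies $S(n)\subset P(F)$. Note that a point of even $F^{2^i}$-period $e$ has $F$-period $2^ie$.

If $n$ does not divide $2^i$, then Lemma 6 applied to $F^{2^i}$ gives $2^{i+1}\in P(F)$. This accounts for all powers of 2 in $S(n)$.

Let $n=2^im$ with odd $m>1$. Then $m\in P(F^{2^i})$. By Proposition 2, $P(F)$ contains all multiples of $2^{i+1}$, and $F^{2^i}$ has a point of period $m'$ for every odd $m'>m$. The $F$-period of this point is $2^{i'}m'$ with $i'\le i$. If $i'<i$, the same argument shows that $P(F)$ contains all multiples of $2^{i'+1}$. In either case $2^im'\in P(F)$. ∎

*Proof of Corollary 1.* Choose a compact interval $J\subset\operatorname{int}I$ whose interior contains $h(I)$. Choose a smooth map $\chi:\mathbb R\to I$ which is the identity on $J$ and is constant near $\pm\infty$. If $F$ is close to the given map, then $F(I\times B)\subset J\times B$. So $F$ has the same cycles as the map $(x,y)\mapsto F(\chi(x),y)$ of $X$. On a small $C^2$-neighborhood these maps admit a common bound $M$, and their derivatives in $y$ are as small as we wish. Theorem 1 applies. ∎

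*Proof of Corollary 2.* We may assume that $|b|\le1/100$ and that $H$ has a cycle. Its first coordinates satisfy $x_{i+1}=a-x_i^2+bx_{i-1}$. So their mean $\mu$ satisfies $\mu^2+(1-b)\mu\le a$. Hence $a\ge-1$ and $H$ has a fixed point.

If $a\ge10$, then $H$ has a horseshoe conjugate to the full shift on two symbols, so $P(H)=\mathbb N$. This is proved in [DN] for $b\ne0$ and is classical for $b=0$.

Let $-1\le a\le10$. The recurrence shows that $|x_i|\le4$ on every cycle. Fix smooth functions $\psi$ and $\chi$ such that:

- $\psi(x)=x^2$ and $\chi(x)=x$ for $|x|\le5$;
- $\psi(x)\ge25$ for $|x|\ge5$, and $|\chi|\le6$ everywhere;
- both functions are constant on each of the rays $x\le-6$ and $x\ge6$.

Consider the map $F(x,y)=(a-\psi(x)+by,\ \chi(x))$ of $\mathbb R\times[-6,6]$. Every point with $|x|>5$ is eventually mapped to a fixed point. Hence $P(F)=P(H)\cup\{1\}=P(H)$. After rescaling $y$, the map $F$ is almost one-dimensional whenever $|b|\le b_0$, with $b_0>0$ independent of $a$. Theorem 1 completes the proof. ∎
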